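# Asymptotic stability of solitary waves of arbitrary amplitude for the improved Boussinesq equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The solitary waves of $u_{tt}-u_{xx}-u_{xxtt}=(|u|^{p-1}u)_{xx}$ are saddle points of infinite index of the energy–momentum functional, so variational stability theory does not apply to them. We prove that for $1<p\le 3$ every solitary wave, however large, is orbitally and asymptotically stable under perturbations of small energy. The same holds for positive combinations of such powers. For $3<p<7$ we obtain an explicit interval of stable speeds. It shows that the Pego–Weinstein instability threshold is sharp for $5<p<7$. The main step is a non-perturbative proof that the linearization has no nonzero eigenvalue in the closed right half-plane of an exponentially weighted space.

## 1. Introduction

Consider the improved (or regularized) Boussinesq equation
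$$u_{tt}-u_{xx}-u_{xxtt}=g(u)_{xx},\qquad x\in\mathbb R. \tag{1.1}$$
Put $f(u)=u+g(u)$ and $W(u)=\int_0^uf$. Let $B=(1-\partial_x^2)^{-1}$, which is convolution with $\frac12e^{-|x|}$. We write (1.1) as a system for $\mathbf u=(u,v)$, with conserved energy $E$:
$$u_t=v_x,\qquad v_t=B\partial_xf(u),\qquad E(\mathbf u)=\int \tfrac12(v^2+v_x^2)+W(u)\,dx. \tag{1.2}$$
Throughout, $g\in C^1(\mathbb R)$ and
$$g(u)=\sum_{j=1}^Ja_ju^{p_j}\quad(u\ge0),\qquad a_j>0,\quad 1<p_1<\dots<p_J=p .$$
For the nonlinear theorem we also assume
$$|g(u)|\le C(|u|^{p_1}+|u|^p),\qquad W(u)\ge C^{-1}(u^2+|u|^{p+1})\qquad(u<0). \tag{G}$$
Then $E(\mathbf u)\asymp\|u\|_2^2+\|u\|_{p+1}^{p+1}+\|v\|_{H^1}^2$. Examples are $g=|u|^{p-1}u$ and the Fermi–Pasta–Ulam nonlinearity $g=a_1u^2+a_2u^3$ with $2a_1^2<9a_2$.

For each $c>1$ there is a solitary wave $\Phi_c(x-ct)$, where $\Phi_c=(\phi_c,-c\phi_c)$ and $\phi_c$ is the positive, even, decaying solution of
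$$c^2(\phi-\phi'')=f(\phi). \tag{1.3}$$
Its amplitude tends to infinity with $c$. We write $\mathcal E(c)=E(\Phi_c)$ and $\gamma=\sqrt{1-c^{-2}}$.

### Previous results

Erbay, Erbay and Erkip [1] constructed solitary waves of $u_{tt}-Lu_{xx}=B(g(u))_{xx}$ in a subsonic and a supersonic regime. They obtained stability results in the first regime. They left open the second, whose prototype is (1.1), because the waves there are saddle points of the energy–momentum functional ([1, Remark 4.9]; see also Smereka [2]).

To our knowledge, the best results for (1.1) are two theorems of Pego and Weinstein.

* For $g=u^p$, the wave is linearly unstable if $p>5$ and $1<c^2<\frac{3(p-1)}{2(p+1)}$ [3]. This is the range where $\mathcal E'(c)<0$.
* For quadratic Boussinesq models of this type, waves of sufficiently small amplitude are *linearly* stable in exponentially weighted norms [4].

We know of no nonlinear stability theorem for any solitary wave of (1.1), and of no linear one away from the small-amplitude limit.

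The same indefiniteness occurs for gravity water waves [5], the Benney–Luke equation [6], Fermi–Pasta–Ulam lattices [7, 8] and the Euler–Poisson system [9]. For these models the spectral condition needed for stability has been verified near the KdV limit, in a hard-sphere limit [10], or by integrability [11]. Otherwise it is a hypothesis, as in [6]. For the "good" Boussinesq equation, asymptotic stability in the whole stable range was proved recently [12], but those waves are constrained minimizers.

### New results

The linearization of (1.2) at $\Phi_c$, in the moving frame, is
$$\mathcal A_c\eta=\big(c\eta_1'+\eta_2',\ c\eta_2'+B\partial_x(f'(\phi_c)\eta_1)\big).$$
For $0<b<b_0:=\sqrt{1-1/c}$, let $\mathcal H^j=\{\eta: e^{bx}\eta\in H^j\times H^{j+1}\}$. Our hypothesis on the speed is
$$(p-1)\sqrt{1-c^{-2}}\le2\qquad\text{and}\qquad \mathcal E'(c)>0. \tag{H}$$

**Theorem A (linear stability).** *Assume (H), and let $j\in\{0,-1\}$. The only spectrum of $\mathcal A_c$ on $\mathcal H^j$ in $\{\operatorname{Re}\lambda\ge0\}$ is the isolated eigenvalue $0$, with generalized eigenspace $\operatorname{span}\{\Phi_c',\partial_c\Phi_c\}$. If $Q$ is the complementary spectral projection, then $\|e^{t\mathcal A_c}Q\|\le Ce^{-t/C}$ for $t\geq 0$.*

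Under (G), the system (1.2) is globally well posed in $\mathcal Y=(L^2\cap L^\infty)\times(H^1\cap W^{1,\infty})$; see Section 6.

**Theorem B (nonlinear stability).** *Assume (G), let $c_0$ satisfy (H), and fix $c_*\in(1,c_0)$. There are $\delta_0,C>0$ with the following property. Suppose $\mathbf u(0)\in\mathcal Y$ and $\delta^2:=E(\mathbf u(0)-\Phi_{c_0})\le\delta_0^2$. Then there are a speed $c_+$ and a $C^1$ function $\xi(t)$ such that $|c_+-c_0|\le C\delta$, $\dot\xi(t)\to c_+$, and*
$$\sup_{t\ge0}E\big(\mathbf u(t)-\Phi_{c_0}(\cdot-\xi(t))\big)\le C\delta^2 .$$
*Moreover, the energy of $\mathbf u(t)-\Phi_{c_+}(\cdot-\xi(t))$ in the region $x\ge c_*t$ tends to $0$ as $t\to\infty$.*

The perturbation need not be localized, nor small in $L^\infty$.

**Corollary C.** *If $p\le3$, then (H) holds for every $c>1$, so all solitary waves $\Phi_c$ are stable. If $g=|u|^{p-1}u$ with $p>3$, then a speed $c>1$ satisfies (H) exactly when*
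$$\frac{3(p-1)}{2(p+1)}<c^2\le\frac{(p-1)^2}{(p-3)(p+1)} .$$
*In particular, for $5<p<7$ stability begins exactly where the instability of [3] ends.*

Two cases are not settled here. We do not treat waves with $(p-1)\gamma>2$, which exist only for $p>3$. Also, $g=u^2$ violates (G), since its energy is unbounded below. For this $g$, Theorem A holds at all speeds, while Theorem B holds for solutions that remain in $\{u\ge-1\}$, as one sees by modifying $g$ on $u<-1$.

### Method

By reflection symmetry, the eigenvalue problem reduces to the vanishing of a quadratic expression in one solution of an ODE, evaluated at the crest (Section 3). We prove three inequalities for this solution on the half-line ahead of the crest (Section 4). They determine the winding number of the quadratic expression (Section 5). The third inequality uses the weight $\phi'/\phi$, as in Martel's virial identity for gKdV [13].

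Section 6 combines weighted linear decay [4] with energy monotonicity [14], following the idea of Mizumachi [8] and of [6]. Equation (1.1) has no smoothing, and its energy does not control $\|u\|_\infty$. We therefore use the linear decay only in a weak norm, after a cut-off, in the spirit of [9, 12].

## 2. The profile

Let $\Gamma(t)=\sum_j\frac{2a_j}{p_j+1}t^{(p_j-1)/2}$. Integrating (1.3) gives
$$c^2(\phi^2-\phi'^2)=2W(\phi),\qquad\text{that is,}\qquad c^2\phi'^2=\phi^2\big(c^2-1-\Gamma(\phi^2)\big). \tag{2.1}$$
From this quadrature, $\phi_c(x)$ is smooth in $(x,c)$, and locally uniformly in $c$,
$$\phi\asymp e^{-\gamma|x|},\qquad |\partial_x^i\partial_c^j\phi|\le C_{ij}(1+|x|)^j\phi. \tag{2.2}$$

**Proof of Corollary C.** By (2.1),
$$\mathcal E(c)=c^2\!\int\phi_c^2\,dx=c^3\sqrt{c^2-1}\int_0^1(\Gamma^{-1})'\big((c^2-1)t\big)\frac{dt}{\sqrt{1-t}}. \tag{2.3}$$
If $p\le3$, then $\Gamma^{-1}$ is convex, so $\mathcal E(c)/c^3$ is increasing and $\mathcal E'>0$. For a pure power, $\mathcal E$ is a positive multiple of $c^3(c^2-1)^{(5-p)/(2p-2)}$. Hence $\mathcal E'>0$ exactly when $2(p+1)c^2>3(p-1)$. The upper bound on $c^2$ restates $(p-1)\gamma\le2$. ∎

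From here through Section 5, a dot denotes the derivative in $\tau=-x$. The half-line $\tau<0$ lies ahead of the crest. On it, set
$$\psi=\dot\phi>0,\qquad \mu=\frac\psi\phi,\qquad \kappa=-\dot\mu,\qquad \beta=\frac{f(\phi)}{c^2\phi},\qquad U=\frac{f'(\phi)}{c^2}.$$
Then
$$\beta=1-\mu^2+\kappa,\qquad (\beta\phi)^{\cdot}=U\psi,\qquad \ddot\psi=(1-U)\psi,\qquad U>0,\qquad \dot U>0 .$$

Put $\nu_j=(p_j-1)/2$ and $S_j=\frac{2a_j}{c^2(p_j+1)}\phi^{2\nu_j}$. By (2.1), $\gamma^2-\mu^2=\sum S_j$, and so $\kappa=\sum\nu_jS_j>0$. Define
$$\nu=\frac{\sum\nu_j^2S_j}{\sum\nu_jS_j},\qquad z=\nu\mu,\qquad r=\frac{(\nu+1)\kappa}\beta,\qquad\theta=1-\frac r\nu,\qquad\zeta=z\theta .$$
Differentiation gives
$$\dot\kappa=2z\kappa,\qquad\dot\beta=2\mu r\beta,\qquad U=(1+2r)\beta. \tag{2.4}$$

**Lemma 2.1.** *If $(p-1)\gamma\le2$, then on $\tau\le0$*
$$\dot\nu\ge0,\qquad 0\le\mu<1,\qquad 0\le z<1,\qquad \nu\kappa\le r\le1,\qquad0<\theta<1 .$$

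*Proof.* Cauchy–Schwarz gives $\dot\nu\ge0$ and $\kappa\le\nu(\gamma^2-\mu^2)$. Since $\nu\gamma\le1$ and $\mu<\gamma<1$, we get $z<1$ and $\nu\kappa\le1-\mu^2/\gamma^2\le1-\mu^2$. Hence $r=(\nu\kappa+\kappa)/(1-\mu^2+\kappa)$ lies in $[\nu\kappa,1]$. Finally, $\theta=(1-\mu^2-\kappa/\nu)/\beta>0$. ∎

## 3. Reduction of Theorem A to a scalar equation

### 3.1 The essential spectrum

We use the following fact [15, V.3.7 and V.3.9]. Suppose $A$ generates an exponentially stable $C_0$-semigroup and $K$ is compact. Then the spectrum of $A+K$ in $\{\operatorname{Re}\lambda\ge0\}$ consists of finitely many isolated eigenvalues of finite algebraic multiplicity. Moreover $e^{t(A+K)}$ decays exponentially on the complementary spectral subspace.

Let $\partial_b=\partial_x-b$ and $V=g'(\phi)\ge0$. Identify $\mathcal H^j$ with $L^2\times L^2$ through
$$\eta\mapsto\big((1+\partial_b)^je^{bx}\eta_1,\ (1+\partial_b)^{j+1}e^{bx}\eta_2\big).$$
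The operators $(1\pm\partial_b)^{-1}V$ and $(1\pm\partial_b)^{-1}V'$ are compact. So, modulo compact operators, $\mathcal A_c$ becomes
$$A_0-\begin{pmatrix}0&0\\V&0\end{pmatrix},\qquad A_0=c\,\partial_b+\begin{pmatrix}0&\partial_b(1+\partial_b)^{-1}\\ \partial_b(1-\partial_b)^{-1}&0\end{pmatrix}.$$
If $\operatorname{Re}k=-b$, then
$$\Big|\frac k{1+k}+\frac{\bar k}{1-\bar k}\Big|=\frac{2b}{|1+k||1-k|}\le\frac{2b}{1-b^2}.$$
Therefore the Hermitian part of the symbol of $A_0$ is at most
$$-b\Big(c-\frac1{1-b^2}\Big)<0. \tag{3.1}$$

Now conjugate by the bounded invertible multiplier $\exp(c^{-1}\int_{-\infty}^xV)$, whose commutators with $(1\pm\partial_b)^{-1}$ are compact. Modulo compact operators we obtain $A_0-V\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. By (3.1), this generates an exponentially stable semigroup. So the quoted fact applies to $\mathcal A_c$.

Generalized eigenfunctions lie in every $\mathcal H^n$, because $\mathcal A_c-c\partial_x$ is bounded on each of these spaces. It remains to find those with $\operatorname{Re}\lambda\ge0$.

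### 3.2 The eigenvalue ODE

Let $\mathcal A_c\eta=cs\,\eta$ with $\operatorname{Re}s\ge0$. Write $\eta=(u,-cw)$ as a function of $\tau$, and let $T=s+\partial_\tau$. The equations are $Tu=\dot w$ and $(1-\partial_\tau^2)Tw=(Uu)^{\cdot}$.

Put $\alpha=\int_{-\infty}^\tau w$ and $a=\alpha-\dot w$. Then $Y=(\alpha,w,a,u)$ satisfies $e^{-b\tau}Y\in H^1$ and
$$\dot\alpha=w,\qquad\dot w=d,\qquad Ta=Uu,\qquad Tu=d,\qquad\text{where } d:=\alpha-a. \tag{3.2}$$
For any solution of (3.2) that decays exponentially at $-\infty$, the function $y=\int_{-\infty}^\tau u$ satisfies
$$\dot y=u,\qquad Ty=w=u+sy. \tag{3.3}$$

The limiting system at $\tau=-\infty$ has characteristic equation $(s+k)^2(1-k^2)=k^2/c^2$. If a root had real part $b\in(0,b_0)$, then $cs$ would be an eigenvalue of the symbol of $A_0$, contradicting (3.1). For large $s>0$ the roots are close to $1$, $-1$ and $-s\pm i/c$. Hence, for all $\operatorname{Re}s\ge0$, one simple root $k(s)$ has $\operatorname{Re}k\ge b_0$, and the other three have $\operatorname{Re}k\le0$.

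Since $U-c^{-2}$ decays exponentially, standard asymptotic ODE theory [3, §1] gives a unique solution $Y(\tau,s)$ of (3.2) with
$$e^{-k\tau}Y\to\Big(1,\ k,\ 1-k^2,\ \frac{k^2}{s+k}\Big)\qquad(\tau\to-\infty),$$
locally uniformly in $s$. It is analytic in $s$ near the closed right half-plane, and real for real $s$. Every solution that is $O(e^{b\tau})$ at $-\infty$ is a multiple of it. From now on $Y$ denotes this solution. Define
$$D(s)=(\alpha w-au)\big|_{\tau=0}=(du+s\alpha y)\big|_{\tau=0}.$$

Since $U$ is even, (3.2) shows that
$$\alpha(\tau)w(-\tau)+w(\tau)\alpha(-\tau)-a(\tau)u(-\tau)-u(\tau)a(-\tau)$$
is constant, and so equals $2D(s)$. If $cs$ is an eigenvalue, this expression is integrable. Thus **every eigenvalue $cs$ with $\operatorname{Re}s\ge0$ satisfies $D(s)=0$.**

### 3.3 The origin

Eigenspaces are one-dimensional by §3.2, and $\mathcal A_c\Phi_c'=0$, $\mathcal A_c\partial_c\Phi_c=-\Phi_c'$. The functional
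$$\Lambda_c(\eta):=E'(\Phi_c)\eta=\int f(\phi_c)\,(\eta_1-\eta_2/c)\,dx$$
annihilates the range of $\mathcal A_c$, because $Bf(\phi)=c^2\phi$. Since $\Lambda_c(\partial_c\Phi_c)=\mathcal E'(c)\ne0$, the generalized kernel is exactly $\operatorname{span}\{\Phi_c',\partial_c\Phi_c\}$.

Theorem A is therefore reduced to the following statement, proved in Section 5.

**Proposition 3.1.** *Under (H), $D(s)\neq0$ whenever $\operatorname{Re}s\ge0$ and $s\ne0$.*

We first record the behaviour at $s=0$.

**Lemma 3.2.** *At $\tau=0$, $u$ has a simple zero at $s=0$. As $s\to0$, $w/u$ has a positive limit, and $D/u^2$ tends to a positive multiple of $\mathcal E'(c)$.*

*Proof.* At $s=0$, $Y$ is a multiple of $(\phi,\psi,\beta\phi,\psi)$. Differentiating (1.3) in $c$ shows that the equations (3.2) at first order in $s$ have a decaying solution with $u$-component $c\partial_c\phi$ and $w$-component $\phi+c\partial_c\phi$. So, after multiplying $Y$ by a nonvanishing analytic factor,
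$$y,\alpha=\phi+O(s),\qquad u=\psi+sc\,\partial_c\phi+O(s^2),\qquad w=\psi+s(\phi+c\,\partial_c\phi)+O(s^2).$$
The errors are uniform relative to $e^{b\tau}$ on $\tau\le0$. Since $\psi(0)=0$ and $\partial_c\phi(0)>0$ by (2.1), the claims about $u$ and $w/u$ follow.

Let $\Omega=\psi d-\dot\psi u$. By (3.2), $T\Omega=s\psi(y+\alpha)$, so $\Omega=s\phi^2+O(s^2)$. At $\tau=0$ we have $d=\dot w=\dot\psi+O(s^2)$ and $u=O(s)$, so $du=-\Omega+O(s^3)$. Writing $\Omega(0)$ and $(\alpha y)(0)$ as integrals of their derivatives gives
$$\begin{aligned}D&=s\int_{-\infty}^0\big[\Omega+y(w-\psi)+\alpha(u-\psi)\big]d\tau+O(s^3)\\&=s^2\int_{-\infty}^0(2\phi^2+2c\phi\,\partial_c\phi)\,d\tau+O(s^3).\end{aligned}$$
By (2.3), the last integral equals $\mathcal E'(c)/(2c)$. ∎

## 4. Three inequalities ahead of the crest

For complex numbers we write $x\cdot x'=\operatorname{Re}(\bar xx')$. For a real quadratic expression $P$ we write $\mathcal TP=\dot P+2(\operatorname{Re}s)P$, so that
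$$\mathcal T(x\cdot x')=Tx\cdot x'+x\cdot Tx' .$$
All quadratic expressions in $(Y,y)$ below vanish at $\tau=-\infty$.

**Lemma 4.1.** *If $\operatorname{Re}s\ge0$ and $\tau\le0$, then*
$$|a|^2/U+|y|^2+|u|^2<2\,y\cdot\alpha. \tag{4.1}$$
*In particular $y\ne0$, $\operatorname{Re}(\alpha/y)>0$ and $|a|^2\le U|\alpha|^2$.*

*Proof.* Let $P$ be the left side. By (3.2) and (3.3),
$$(2\,y\cdot\alpha-P)^{\cdot}=2(\operatorname{Re}s)P+\dot U|a|^2/U^2 .$$
This is nonnegative. It is positive near $-\infty$, because $1-k^2\ne0$. ∎

**Lemma 4.2.** *Let $s=i\sigma$ with $\sigma\in\mathbb R\setminus\{0\}$. Then*
$$\operatorname{Im}(\bar ud)=\sigma\,y\cdot\alpha, \tag{4.2}$$
*so $u\ne0$ for $\tau\le0$. Moreover,*
$$\alpha\cdot w+a\cdot u>0\quad\text{at }\tau=0. \tag{4.3}$$

*Proof.* The derivative of $\operatorname{Im}(\bar\alpha w-\bar au)$ is $\operatorname{Im}(\bar dd)=0$, so this quantity vanishes. Substituting $w=u+sy$ gives (4.2).

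*Step 1: $\Delta:=|w|^2-|u|^2$ is positive for $\tau<0$.* We have
$$\dot\Delta=2w\cdot d-2u\cdot d,\qquad \dot d=w-Uu+sa,\qquad Td=w-Uu+s\alpha .$$
Differentiate $w\cdot d$ using $\partial_\tau$, and $u\cdot d$ using $T$. This gives
$$\tfrac12\ddot\Delta=(w-u)\cdot(w-Uu)+w\cdot sa-u\cdot s\alpha .$$
The first term equals $\frac12(1-U)\Delta+\frac12(1+U)\sigma^2|y|^2$. By (4.2), the other two sum to $\sigma^2y\cdot(a+\alpha)$. Using (4.1),
$$\begin{aligned}\ddot\Delta-(1-U)\Delta&=\sigma^2\big[(1+U)|y|^2+2y\cdot a+2y\cdot\alpha\big]\\&\ge\sigma^2\big[2|y|^2+|a+Uy|^2/U\big]>0 .\end{aligned}$$
Hence $\psi\dot\Delta-\dot\psi\Delta$ is increasing and positive, and so $\Delta/\psi$ is increasing. It tends to $0$ at $-\infty$, because $2b_0>\gamma$. Thus $\Delta>0$.

*Step 2.* Let
$$F=\beta\phi,\qquad C_0=\tfrac12(\phi(0)+F(0)),\qquad \varrho=C_0-\tfrac12(\phi+F).$$
Both $\phi$ and $F$ increase on $\tau<0$, and $F(0)>\phi(0)$. So $\varrho\ge0$ and $C_0>\phi$. Set
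$$H=(C_0-\phi)\,\alpha\cdot w-(C_0-F)\,a\cdot u+\tfrac12\psi\,(|\alpha|^2-|a|^2).$$
Using $\dot F=U\psi$ and $\dot\psi=\phi-F$, we find
$$\dot H=(C_0-\phi)|w|^2-(C_0-F)U|u|^2+\varrho|d|^2$$
and
$$(\varrho\dot\psi)^{\cdot}=\big[(C_0-\phi)-(C_0-F)U\big]\psi .$$
Therefore
$$\Big(H-\varrho\frac{\dot\psi}\psi|u|^2\Big)^{\cdot}=(C_0-\phi)\Delta+\varrho\Big|d-\frac{\dot\psi}\psi u\Big|^2>0 .$$
As $\tau\to0$ we have $\varrho=O(\tau^2)$ and $\dot\psi/\psi=O(1/|\tau|)$. Hence
$$0<H(0)=\tfrac12\big(F(0)-\phi(0)\big)\,(\alpha\cdot w+a\cdot u)\big|_{\tau=0}.\qquad∎$$

The next lemma is the only place where the condition $(p-1)\gamma\le2$ is needed.

**Lemma 4.3.** *If $(p-1)\gamma\le2$ and $\operatorname{Re}s\ge0$, then $|y-u|\le|y|$ at $\tau=0$.*

*Proof.* Put $\ell=1-\mu$ and $n=U/\beta=1+2r$. Introduce
$$X=\frac a\beta-y,\qquad Z=u-\frac{\mu a}\beta,\qquad m=\alpha-w-\ell y,\qquad G=X+Z .$$
These all vanish on the translation mode $s=0$. By (2.4), (3.2) and (3.3),
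$$\begin{aligned}\dot y&=\mu y+\mu X+Z,&\qquad T(y+X)&=\mu y+\mu X+nZ,\\ \dot m&=-m+(\ell+\kappa)X-\ell Z,& T(y-Z)&=\mu y-m+X+n\mu Z .\end{aligned}$$
In particular, $TG=m+\ell(nZ-X)$.

*Step 1: an identity in which $y$ cancels.* Let $\pi_1=\mu\ell$, $\pi_2=\mu\ell+\kappa$, and
$$R_0=(\pi_1+\pi_2)|y|^2+2\mu\,y\cdot m,\qquad P_0=\pi_1|y+X|^2+\pi_2|y-Z|^2+\mu^2|G|^2 .$$
We expand $\dot R_0$ and $\mathcal TP_0$ with the help of
$$\dot\pi_1=(2\mu-1)\kappa,\qquad\dot\pi_2=\dot\pi_1+2z\kappa,\qquad\pi_1+\mu\pi_2=\mu\beta,$$
$$(n-1)\mu=2(z-\zeta),\qquad(n-1)\mu\beta=2(\mu+z)\kappa,\qquad(n-1)\mu(1-\mu^2)=2(\mu+\zeta)\kappa .$$
The terms containing $y$ are the same in both expansions, namely
$$\Sigma=\big[\dot\pi_1+\dot\pi_2+2\mu(\pi_1+\pi_2)\big]|y|^2+2y\cdot\big[\pi_2(Z-m)+(\pi_1+2\mu\pi_2)X\big].$$
In full,
$$\begin{aligned}\dot R_0&=\Sigma+2m\cdot(\mu Z+\mu^2X),\\ \mathcal TP_0&=\Sigma+2m\cdot\big((\mu+\kappa)Z+\mu^2X\big)\\&\qquad-\kappa\big[|X|^2+2(1-2\zeta)X\cdot Z+(1+2\mu+2z-4\zeta)|Z|^2\big].\end{aligned}$$
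Subtracting,
$$\dot R_0-\mathcal TP_0=\kappa\big[|G|^2-4\zeta\,G\cdot Z+2(\mu+z)|Z|^2-2m\cdot Z\big]. \tag{4.4}$$

*Step 2: two corrections.* Let
$$R=R_0-j|m|^2,\qquad P=P_0-h|G|^2,\qquad j=\frac\kappa{2\ell+\kappa},\qquad h=\frac{\kappa\zeta}2 .$$
We have $\zeta=\mu(\nu-r)$ and $\dot r=\dot\nu\kappa/\beta+2\zeta r$. With Lemma 2.1, this gives
$$2j-\frac{dj}{d\tau}=\frac{4\kappa\,[\ell(1-z)+\kappa]}{(2\ell+\kappa)^2},$$
$$\frac{\dot h}\kappa=\zeta^2-\frac{\nu\kappa\theta}2+\frac{\mu\dot\nu}2\Big(1-\frac\kappa\beta\Big)\ge\zeta^2-\frac{r\theta}2 .$$
In terms of $G$,
$$\dot m=-m+(\ell+\kappa)G-(2\ell+\kappa)Z,\qquad TG=m-\ell G+2\ell(1+r)Z .$$
Put $M=m/(2\ell+\kappa)$. The term $m\cdot Z$ in (4.4) cancels, and we obtain
$$\frac{\dot R-\mathcal TP}\kappa\ge k_0|G|^2-2\zeta k_1\,G\cdot Z+2(\mu+z)|Z|^2-2k_2\,G\cdot M+4k_3|M|^2, \tag{4.5}$$
where
$$\begin{aligned}k_0&=1+\zeta^2-\tfrac12r\theta-\ell\zeta,&\qquad k_1&=1+\mu-\ell r,\\ k_2&=\ell(1-\zeta)+\kappa(1-\tfrac12\zeta),& k_3&=\ell(1-z)+\kappa .\end{aligned}$$

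*Step 3: the form (4.5) is nonnegative for $\tau<0$.* Complete the squares in $Z$ and $M$. It then suffices to show
$$k_0-\frac{\zeta^2k_1^2}{2(\mu+z)}\ \ge\ \frac34-\frac\theta2\ \ge\ \frac{k_2^2}{4k_3}. \tag{4.6}$$

For the first inequality, note that $0\le k_1\le1+\mu$ and $\zeta(1+\mu)\le\mu+z$. So the subtracted term is at most $\zeta k_1/2$. Also $2\ell+k_1=3-\mu-\ell r\le3-r$. Since $r\le1$ and $\zeta\le\theta$, the left side of (4.6) is at least
$$1+\zeta^2-\tfrac32\zeta-\tfrac r2(\theta-\zeta)\ \ge\ 1+\zeta^2-\zeta-\tfrac\theta2\ \ge\ \tfrac34-\tfrac\theta2 .$$

For the second inequality, let $k_4=\ell(z-\zeta)=\ell\mu r$, so that $0\le k_4\le\mu$. Since $\ell(z+\mu)\le1-\mu^2\le\beta$, we also have
$$k_4=\ell(z+\mu)\kappa/\beta\le\kappa\le k_3 .$$
Now $0\le k_2\le k_3+k_4\le\ell+\kappa$. Hence
$$k_2^2/k_3\le(k_3+k_4)+2k_4\le(\ell+\kappa)+\mu+\kappa=1+2\kappa .$$
Finally $\kappa\le r/\nu=1-\theta$. This proves (4.6).

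*Step 4: conclusion.* Since $G=(y+X)-(y-Z)$, we have $P_0\ge(\frac12\mu\ell+\mu^2)|G|^2\ge\frac12\mu|G|^2$. Also $h=\frac12\mu\theta\,\nu\kappa\le\frac12\mu$. So $P\ge0$, and
$$(R-P)^{\cdot}=(\dot R-\mathcal TP)+2(\operatorname{Re}s)P\ge0 .$$
At $\tau=0$ we have $\mu=h=0$ and $Z=u$. Therefore
$$0\le R-P=\kappa\,(|y|^2-|y-u|^2)-j|m|^2.\qquad∎$$

## 5. Proof of Proposition 3.1

In this section everything is evaluated at $\tau=0$.

By Lemma 4.1, $q(s)=u/y$ is analytic near the closed right half-plane. By Lemma 4.3, $|1-q|\le1$ on that half-plane. The function $q$ vanishes at $0$, and by Lemma 4.2 nowhere else on the imaginary axis. By the maximum principle it has no zero with $\operatorname{Re}s>0$. So for $s\ne0$,
$$0<|q|\le2,\qquad\operatorname{Re}q\ge\tfrac12|q|^2,\qquad|\operatorname{Arg}q|\le\tfrac\pi2-\tfrac12|q|. \tag{5.1}$$
By Lemma 3.2, $\mathcal M(s)=D(s)/u^2$ is analytic near the closed half-plane, and $\mathcal M(0)>0$. Also $\mathcal M(\bar s)=\overline{\mathcal M(s)}$. We count the zeros of $\mathcal M$.

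**The imaginary axis.** Let $s=i\sigma$ with $\sigma>0$. From $D=du+s\alpha y$ and (4.2),
$$\operatorname{Im}\mathcal M=2\sigma\operatorname{Re}(\alpha/u)\operatorname{Re}(1/q). \tag{5.2}$$
From $D=\alpha w-au$ and (4.3),
$$\operatorname{Re}\mathcal M=2\operatorname{Re}\frac\alpha u\operatorname{Re}\frac wu-\frac{\alpha\cdot w+a\cdot u}{|u|^2}<2\operatorname{Re}\frac\alpha u\operatorname{Re}\frac wu. \tag{5.3}$$
If $\operatorname{Im}\mathcal M=0$, then (5.1) and (5.2) force $\operatorname{Re}(\alpha/u)=0$, and (5.3) gives $\mathcal M<0$. Hence $\mathcal M(i\sigma)\notin[0,\infty)$.

For small $\sigma$, both $\operatorname{Re}\mathcal M$ and $\operatorname{Re}(w/u)$ are positive by Lemma 3.2. Then (5.3) gives $\operatorname{Re}(\alpha/u)>0$, and (5.2) gives $\operatorname{Im}\mathcal M>0$. So the continuous argument $\vartheta_0(\sigma)$ of $\mathcal M(i\sigma)$ with $\vartheta_0(0)=0$ satisfies
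$$0<\vartheta_0(\sigma)<2\pi\qquad\text{for all }\sigma>0 .$$

**A large semicircle.** Since $w/y=q+s$,
$$\mathcal M=\frac\alpha y\,(q+s)\,q^{-2}\,\Big(1-\frac a\alpha\,\frac q{q+s}\Big).$$
The first two factors have positive real part. By Lemma 4.1, the last is $1+O(|q|/|s|)$ uniformly for large $|s|$. So $\mathcal M\ne0$ on the right semicircle $|s|=S$ when $S$ is large. Summing principal arguments, with $-2\operatorname{Arg}q$ for the third factor, defines a continuous argument $\vartheta$ on it with $\vartheta(S)=0$. By (5.1),
$$\vartheta(iS)\le\frac\pi2+\frac\pi2+(\pi-|q|)+\frac{C|q|}S<2\pi .$$

**The count.** By the argument principle and conjugation symmetry, the number of zeros in the half-disc is $(\vartheta(iS)-\vartheta_0(S))/\pi$. The numerator is a difference of two arguments of the same number, so it lies in $2\pi\mathbb Z$. It is nonnegative and less than $2\pi$. Hence it is zero. This proves Proposition 3.1 and Theorem A. ∎

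## 6. Proof of Theorem B

The auxiliary notation of Sections 2–5 is no longer in force, except for $\Lambda_c$. A dot now denotes $d/dt$.

### 6.1 Global existence

Since $B\partial_x^2=B-1$, the right side of (1.2) is locally Lipschitz on $\mathcal Y$. So there is a unique maximal solution, it is $C^1$ in $t$, and it conserves $E$.

As $|f|\le C(1+W)$, the energy bounds $\|Bf(u)\|_\infty$. From $u_{tt}+f(u)=Bf(u)$ we get $\partial_t(\frac12u_t^2+W(u))\le C|u_t|$ for almost every $x$. So $u$ and $v_x=u_t$ stay bounded on bounded time intervals, and the solution is global.

### 6.2 Modulation

Let $\Lambda^0(\eta)=\int\phi_{c_0}'\eta_1\,dx$. The matrix of $(\Lambda^0,\Lambda_{c_0})$ on $(\Phi_{c_0}',\partial_c\Phi_{c_0})$ is diagonal and invertible. By the implicit function theorem, while $\mathbf u$ stays near the orbit of $\Phi_{c_0}$, there are $C^1$ functions $\xi(t),c(t)$ with
$$\mathbf u(t,\cdot+\xi(t))=\Phi_{c(t)}+\eta(t),\qquad\Lambda^0(\eta)=\Lambda_{c}(\eta)=0 .$$
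With $\phi=\phi_{c(t)}$, define
$$h=f(\phi+\eta_1)-f(\phi),\qquad N=h-f'(\phi)\eta_1,$$
$$\mathfrak e_1=W(\phi+\eta_1)-W(\phi)-f(\phi)\eta_1,\qquad \mathfrak e=\mathfrak e_1+\tfrac12(\eta_2^2+\eta_2'^2).$$
Then
$$\eta_t=\mathcal A_c\eta+(\dot\xi-c)\eta'+(0,B\partial_xN)+\mathsf R,\qquad\mathsf R=(\dot\xi-c)\Phi_c'-\dot c\,\partial_c\Phi_c, \tag{6.1}$$
and, because $\Lambda_c(\eta)=0$,
$$E(\mathbf u)=\mathcal E(c(t))+\int \mathfrak e\,dx. \tag{6.2}$$

**Pointwise bounds.** We have $\mathfrak e_1>0$ whenever $\eta_1\ne0$. Indeed, $W$ is strictly convex on $[0,\infty)$, and its tangent lines there are nonpositive on $(-\infty,0)$, where $W>0$. Use Taylor's formula for small $\eta_1$, (G) for large $\eta_1$, and compactness in between. This gives $\mathfrak e_1\asymp\eta_1^2+|\eta_1|^{p+1}$ and, for every $\vartheta>0$,
$$|N|\le\vartheta\sqrt{\mathfrak e_1}+C_\vartheta \mathfrak e_1,\qquad|h|\le(1+\vartheta)f'(\phi)\sqrt{2\mathfrak e_1}+C_\vartheta \mathfrak e_1. \tag{6.3}$$

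If $|\eta_1|\le\phi/2$, then $|N|\le C\phi^{p_1-2}\eta_1^2$. Otherwise $|N|\le C(|\eta_1|^{p_1}+|\eta_1|^p)$. In both cases $\phi|N|\le C\phi^{\min(1,p_1-1)}\mathfrak e_1$.

By (2.2) we can therefore fix $a\in(0,1)$ with the following property for $c$ near $c_0$. The functions $\phi$, $f(\phi)$, $g'(\phi)$ and their $x$- and $c$-derivatives are $O(e^{-a|x|})$, and
$$(|\phi'|+|\partial_c\phi|)\,|N|\le Ce^{-a|x|}\mathfrak e. \tag{6.4}$$

**Bootstrap.** Initially $|c(0)-c_0|\le C\delta$ and $\int \mathfrak e\le C\delta^2$. We work on an interval $[0,T]$ where
$$|c-c_0|\le\epsilon,\qquad\int \mathfrak e\le\epsilon^2, \tag{6.5}$$
with $\epsilon$ small, to be chosen. Constants do not depend on $T$ or $\epsilon$.

Differentiating the two constraints gives
$$(\dot\xi-c)\,\Lambda^0(\Phi_c'+\eta')=\int\phi_{c_0}''(c\eta_1+\eta_2), \tag{6.6}$$
$$\dot c\,\big[\mathcal E'(c)-(\partial_c\Lambda_c)(\eta)\big]=(\dot\xi-c)\Lambda_c(\eta')+c\int\phi'N .$$
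Hence
$$|\dot\xi-c|^2+|\dot c|\le CL,\qquad L(t):=\int e^{-a|x|}\mathfrak e\,dx. \tag{6.7}$$
In particular $\dot\xi\ge\frac12(c_0+c_*)$ when $\epsilon$ is small.

### 6.3 Weighted energy

Let $\rho$ be $C^1$, bounded, with bounded derivative. Computing in the original frame, where the solution is $C^1$ in $t$, we find
$$\frac d{dt}\int\rho\,\mathfrak e=-\int\rho'\,(\dot\xi\,\mathfrak e+\eta_2Bh)+\int\rho\,\mathsf S, \tag{6.8}$$
where
$$\mathsf S=(\dot c\,\partial_c\phi-\dot\xi\phi')N+h\mathsf R_1+\eta_2\mathsf R_2+\eta_2'\mathsf R_2' .$$
By (6.3) and (6.4), there is a constant $K_0$ such that
$$|\mathsf S|\le K_0e^{-a|x|}\big(\mathfrak e+|\dot\xi-c|^2+\dot c^2\big). \tag{6.9}$$

Fix $c_1\in(1,c_*)$. Then fix $b>0$, admissible in Theorem A at the speed $c_0$, with
$$8b\le a,\qquad \frac{(1+b)^2}{1-3b}<c_1 .$$
Let $\omega$ be a bounded positive weight with $|\omega'|\le4b\omega$. By Young's inequality, $B$ is bounded on $L^1(\omega\,dx)$ and on $L^2(\omega\,dx)$, uniformly in $\omega$. In particular,
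$$\int\omega\,(B\mathfrak e)^2\le\|B\mathfrak e\|_\infty\int\omega\,B\mathfrak e\le C\epsilon^2\int\omega\,\mathfrak e. \tag{6.10}$$

**Lemma 6.1.** *Let $\rho'=\lambda\omega$, with $\omega$ as above and $\omega(0)\le1$. Suppose $1\le\lambda\le K_1$ and $|\lambda(x)-\lambda(\pm\infty)|\le K_1e^{-a|x|/2}$ for $\pm x\ge0$. Then*
$$\int\rho'\,|\eta_2Bh|\le c_1\int\rho'\mathfrak e+C\int_{|x|\le R_0}\eta_2^2$$
*for small $\epsilon$. The constants $R_0$, $C$ and the smallness of $\epsilon$ depend on the weight only through $K_1$.*

*Proof.* If $R_0$ is large, then for $|x|\ge R_0$ and all $x'$,
$$f'(\phi(x'))\sqrt{\rho'(x)/\rho'(x')}\le(1+b)e^{3b|x-x'|}.$$
Indeed, $\omega$ contributes at most $e^{2b|x-x'|}$. The remaining factor is close to $1$ if $|x-x'|\le R_0/2$, and is at most $e^{bR_0/2}$ in any case.

Now use (6.3) with $\vartheta=b$, Young's inequality and (6.10). The region $|x|\ge R_0$ contributes at most
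$$\Big(\frac{(1+b)^2}{1-3b}+C\epsilon\Big)\int\rho'\mathfrak e .$$
The region $|x|\le R_0$ contributes at most $C\|\eta_2\|_{L^2(-R_0,R_0)}(\int\rho'\mathfrak e)^{1/2}$. The arithmetic–geometric mean inequality finishes the proof. ∎

For a large parameter $R$, take
$$\omega(x)=\begin{cases}e^{2bx},&x\le0,\\ e^{4bx},&0\le x\le R,\\ e^{4b(2R-x)},&x\ge R,\end{cases}$$
and
$$\rho=e^{\Theta}\int_{-\infty}^x\omega,\qquad\Theta(x)=\frac{2K_0}{c_*-c_1}\int_{-\infty}^xe^{-a|x'|}dx'.$$
Since $\int_{-\infty}^x\omega\le b^{-1}e^{4b|x|}\omega(x)$, Lemma 6.1 applies with $K_1$ independent of $R$. Below, $C$ is independent of $R$, while $C_R$ may depend on it. Put
$$I(t)=\int\rho'\mathfrak e\ \ge\ \int\omega\,\mathfrak e\ \ge\ L(t).$$

Let $\chi$ be a translate of a fixed smooth cut-off, equal to $1$ for $x\le R$ and to $0$ for $x\ge R+1$. Set $z=\chi\eta$, and let $\|\cdot\|_*$ be the norm of $\mathcal H^{-1}$. If $|F|+|F'|\le Ce^{-a|x|}$, then
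$$\Big|\int Fz_i\Big|\le C\|z\|_*,\qquad\Big|\int F(\eta_i-z_i)\Big|\le Ce^{-bR}I^{1/2}\qquad(i=1,2). \tag{6.11}$$
So (6.6) and (6.7) give
$$|\dot\xi-c|^2+\dot c^2\le C\|z\|_*^2+C(e^{-2bR}+\epsilon^2)I .$$
Because $\rho'\ge\Theta'\rho$, we also have $K_0\int\rho\,e^{-a|x|}\mathfrak e\le\frac12(c_*-c_1)I$. Moreover $\int\rho\,e^{-a|x|}\le C$.

Insert these bounds and Lemma 6.1 into (6.8). For $R$ large and $\epsilon$ small,
$$\frac d{dt}\int\rho\,\mathfrak e+\frac{c_*-c_1}4\,I\le C\|z\|_*^2. \tag{6.12}$$

### 6.4 The weak norm

The function $z$ is continuous in $\mathcal H^0$ and $C^1$ in $\mathcal H^{-1}$. By (6.1),
$$z_t=\mathcal A_{c_0}z+\mathsf R^0+\mathsf F,\qquad\mathsf R^0=(\dot\xi-c)\Phi_{c_0}'-\dot c\,\partial_c\Phi_{c_0},$$
where
$$\mathsf F=[\chi,\mathcal A_{c_0}]\eta+\chi\big\{(\mathcal A_c-\mathcal A_{c_0})\eta+(\dot\xi-c)\eta'\big\}+\chi\,(0,B\partial_xN)+(\chi\mathsf R-\mathsf R^0).$$
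We bound the four terms in $\|\cdot\|_*$. Note that $e^{2bx}\le\omega$ on the support of $\chi$ when $R\ge3$.

1. The local part of the commutator is supported in $[R,R+1]$. The kernel of $[\chi,B\partial_x]$ is $O(e^{-|x-R|-|x'-R|})$. Since $\omega(x')\ge e^{4bR}e^{-4b|x'-R|}$, the first term is at most $Ce^{bR}e^{-2bR}I^{1/2}$.
2. The second term is at most $C\epsilon I^{1/2}$, because $\|\cdot\|_*$ is one derivative weaker than the energy norm.
3. Since $|B\partial_xN|\le B|N|$, (6.3) and (6.10) bound the third term by $C(\vartheta+C_\vartheta\epsilon)I^{1/2}$.
4. By (2.2) and (6.7), the fourth term is at most $C(\epsilon+e^{-bR})I^{1/2}$.

Thus $\|\mathsf F\|_*\le C\varsigma I^{1/2}$, where $\varsigma=e^{-bR}+\vartheta+(1+C_\vartheta)\epsilon$.

The functionals $\Lambda^0$ and $\Lambda_{c_0}$ are coordinates on the generalized kernel. So the constraints on $\eta$ and (6.11) give
$$\|z\|_*\le C\big(\|Qz\|_*+|\Lambda^0z|+|\Lambda_{c_0}z|\big)\le C\|Qz\|_*+C\varsigma I^{1/2}.$$
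Since $Q\mathsf R^0=0$, Theorem A with $j=-1$, Duhamel's formula and Young's inequality yield
$$\int_0^T\|z\|_*^2\,dt\le C_R\delta^2+C\varsigma^2\int_0^TI\,dt .$$
Choose $R$ large, then $\vartheta$ small, then $\epsilon$ small, so that $\varsigma$ is small. Integrating (6.12) gives
$$\int_0^TI\,dt\le C_R\delta^2. \tag{6.13}$$

### 6.5 Conclusion

The parameter $R$ is now fixed. By (6.7) and (6.13), $\int_0^T|\dot c|\,dt\le C\delta^2$. Hence $|c-c_0|\le C\delta$, and (6.2) gives $\int \mathfrak e\le C\delta^2$ on $[0,T]$.

If $\delta_0$ is small, this strictly improves (6.5). So the decomposition and all these bounds hold for every $t\ge0$. This proves the orbital estimate. It also shows that $c(t)$ converges to some $c_+$ with $|c_+-c_0|\le C\delta$.

Finally, for $A>0$ let
$$\rho_A(t,x)=\tfrac12\big[1+\tanh\big(2b(x+\xi(t)-c_1t-A)\big)\big].$$
For this time-dependent weight, (6.8) holds with $c_1$ in place of $\dot\xi$ in the first integral. Lemma 6.1 with $\lambda=1$, together with (6.7) and (6.9), gives
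$$\frac d{dt}\int\rho_A\mathfrak e\le CL\le CI .$$
Since $c_1<c_*$, for every $t_0$ and $A$,
$$\limsup_{t\to\infty}\int_{x+\xi(t)\ge c_*t}\mathfrak e(t)\,dx\le\int\rho_A(t_0)\,\mathfrak e(t_0)\,dx+C\int_{t_0}^\infty I\,dt .$$
Let $A\to\infty$ and then $t_0\to\infty$. By (6.13), the left side is $0$. Together with $c(t)\to c_+$, this is the asserted convergence.

Since $\xi(t)-c_*t\to\infty$, it also follows that $L(t)\to0$. By (6.7), $\dot\xi\to c_+$. ∎

## References

1. H. A. Erbay, S. Erbay, A. Erkip, *Existence and stability of traveling waves for a class of nonlocal nonlinear equations*, arXiv:1407.0219.
2. P. Smereka, *A remark on the solitary wave stability for a Boussinesq equation*, in Nonlinear Dispersive Wave Systems, World Scientific, 1992, 255–263.
3. R. L. Pego, M. I. Weinstein, *Eigenvalues, and instabilities of solitary waves*, Philos. Trans. Roy. Soc. London A 340 (1992), 47–94.
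4. R. L. Pego, M. I. Weinstein, *Convective linear stability of solitary waves for Boussinesq equations*, Stud. Appl. Math. 99 (1997), 311–375.
5. R. L. Pego, S.-M. Sun, *Asymptotic linear stability of solitary water waves*, Arch. Ration. Mech. Anal. 222 (2016), 1161–1216.
6. T. Mizumachi, R. L. Pego, J. R. Quintero, *Asymptotic stability of solitary waves in the Benney–Luke model of water waves*, Differential Integral Equations 26 (2013), 253–301.
7. G. Friesecke, R. L. Pego, *Solitary waves on Fermi–Pasta–Ulam lattices: IV. Proof of stability at low energy*, Nonlinearity 17 (2004), 229–251.
8. T. Mizumachi, *Asymptotic stability of lattice solitons in the energy space*, Comm. Math. Phys. 288 (2009), 125–144.
9. J. Bae, S. Cuccagna, M. Maeda, *Conditional asymptotic stability of solitary waves of the Euler–Poisson system on the line*, arXiv:2603.05334.
10. M. Herrmann, K. Matthies, *Stability of high-energy solitary waves in Fermi–Pasta–Ulam–Tsingou chains*, Trans. Amer. Math. Soc. 372 (2019), 3425–3486.
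11. T. Mizumachi, R. L. Pego, *Asymptotic stability of Toda lattice solitons*, Nonlinearity 21 (2008), 2099–2111.
12. J. Bae, S. Cuccagna, D. Del Santo, M. Maeda, *The asymptotic stability of the stable solitons of the generalized good Boussinesq equation*, arXiv:2610.25939.
13. Y. Martel, *Linear problems related to asymptotic stability of solitons of the generalized KdV equations*, SIAM J. Math. Anal. 38 (2006), 759–781.
14. Y. Martel, F. Merle, *Asymptotic stability of solitons of the subcritical gKdV equations revisited*, Nonlinearity 18 (2005), 55–80.
15. K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
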